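\documentclass[12pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title{Toric Relations in Complex Cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Smooth projective toric varieties are known to generate the complex cobordism ring. This paper determines all of the relations among them. Two such varieties are cobordant exactly when they are joined by equivariant blow-ups and blow-downs that can be paired off so that the members of each pair have the same center and normal bundle. It follows that Chern numbers are the only invariants of these varieties, with values in any abelian group, whose change under a blow-up is determined locally. The proof identifies $\Omega_{2n}^{U}$ with the $\GL_{n}(\Z)$-coinvariants of the sign-twisted top homology of the complex of partial bases of $\Z^{n}$. This gives a purely combinatorial model of the complex cobordism ring.
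\end{abstract}

\maketitle

\section{Introduction}

By the work of Milnor and Novikov, the complex cobordism ring $\Omega_{*}^{U}$ is a polynomial ring with one generator in each positive complex dimension (see \cite{Stong}). Much effort has since gone into realizing this ring by manifolds that are easy to compute with. Buchstaber and Ray proved that smooth projective toric varieties generate it \cite{BR}. Wilfong conjectured that each polynomial generator can be represented by a single such variety, and he proved this in complex dimension $n$ when $n$ is odd or $n+1$ is a prime power \cite{Wilfong}. Solomadin and Ustinovskiy settled the remaining dimensions \cite{SU}. The last two papers, like an earlier construction of Johnston \cite{Johnston}, adjust a cobordism class by means of blow-ups. They rely on the fact that the effect of a blow-up depends only on its center and normal bundle (see \cite[Section 4.5]{Hitchin} and \cite{Wilfong2}).

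These results supply generators. To describe $\Omega_{*}^{U}$ in terms of fans, one also needs the relations. Levine and Pandharipande presented the ring by \emph{all} smooth projective varieties modulo double point degenerations \cite{LP}, and Lee and Pandharipande extended this to varieties with bundles \cite{LeeP}. Their arguments use general sections of line bundles, so they do not stay among toric varieties. In the equivariant direction, toric varieties and their topological analogues are classified up to equivariant cobordism by their fixed point data, which form cycles in a certain simplicial complex \cite{CLT,Darby,HM}. This classification does not say which relations appear when the torus action is forgotten.

The goal here is to find those relations. It turns out that the locality of blow-ups accounts for all of them.

\begin{defn}
Let $X$ be a smooth projective toric variety of dimension $n$, and let $\rho$ be a cone of its fan of dimension at least two. The \emph{type} of the blow-up $\Bl_{\rho}X$ is the class under $\GL_{n}(\Z)$ of the pair consisting of $\rho$ and its closed star. Geometrically, the type records the center and its equivariant normal bundle, up to an automorphism of the torus.
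\end{defn}

\begin{thm}\label{pairing}
Two smooth projective toric varieties of the same dimension are complex cobordant if and only if they are joined by a finite sequence of equivariant blow-ups, blow-downs, and isomorphisms in which each type is blown up exactly as often as it is blown down.
\end{thm}

This will be deduced from a presentation of the cobordism groups.

\begin{thm}\label{presentation}
The group $\Omega_{2n}^{U}$ is the abelian group generated by the isomorphism classes of $n$-dimensional smooth projective toric varieties, subject only to the relations
\[
[\Bl_{\rho}X]-[X]=[\Bl_{\rho'}X']-[X']
\]
for pairs of blow-ups of the same type.
\end{thm}

In other words, suppose an invariant of these varieties takes values in an abelian group $A$, and suppose its change under a blow-up depends only on the type. Then the invariant is a Chern number, meaning that it is given by a homomorphism $\Omega_{2n}^{U}\to A$.

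Both theorems rest on a description of $\Omega_{*}^{U}$ that mentions no manifolds. Let $\mathcal{B}_{n}$ be the simplicial complex whose simplices are the subsets of $\Z^{n}$ that extend to bases. This complex is familiar from the study of the homology of $\GL_{n}(\Z)$ \cite{Maazen}. The maximal cones of a complete regular fan form an $(n-1)$-cycle in it.

\begin{thm}\label{coinv}
Sending a smooth projective fan to the cobordism class of its toric variety induces an isomorphism
\[
H_{0}\bigl(\GL_{n}(\Z);\,\widetilde{H}_{n-1}(\mathcal{B}_{n};\Z)\otimes\det\bigr)\cong\Omega_{2n}^{U}.
\]
These isomorphisms form a ring isomorphism, where cycles are multiplied by taking joins.
\end{thm}

All three theorems hold over the integers and in every dimension. The proofs borrow two ideas. The first is to obtain a presentation from the weak factorization theorem, as Bittner did for the Grothendieck ring of varieties \cite{Bittner}. The second, from \cite{LP}, is to recover the formal group law from blow-ups and $\CP^{1}$-bundles. In place of general sections, we show that any invariant of a family of toric fiber bundles is governed by a single polynomial. Identities between small fans then become functional equations, and one of these is Lazard's cocycle equation.

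Section 2 introduces the chains that will stand in for toric varieties, and it states a version of Theorem \ref{coinv} that includes line bundles. That version is proved by induction, with the line bundles treated in Section 3 and the varieties themselves in Section 4. Section 5 deduces Theorems \ref{pairing} and \ref{presentation}. Section 6 gives two consequences and some remaining questions.

\section{Toric Varieties and Balanced Chains}

See \cite{CLS} for the basic facts about toric varieties. In what follows, a \emph{fan} is always complete, regular, and normal to a polytope, so it corresponds to a smooth projective toric variety. A cone is identified with the set of its primitive ray generators. We need the toric weak factorization theorem of Morelli and W\l odarczyk \cite{Morelli,Wlod}, in the following refined form.

\begin{thm}[{\cite[Theorem 0.1.1 and Section 2.7]{AKMW}}]\label{wf}
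Any two fans $\Sigma$ and $\Sigma'$ in the same lattice are joined by a sequence of fans in which each step is a regular star subdivision or the inverse of one. The sequence can be chosen so that each of its members refines $\Sigma$ or $\Sigma'$ and contains every cone common to $\Sigma$ and $\Sigma'$.
\end{thm}

It is convenient to treat varieties, line bundles, and fiber bundles in a single notation.

\begin{defn}
A \emph{pair} $(V,K)$ of dimension $d$ consists of a lattice $V$ and a sublattice $K$ such that $V/K\cong\Z^{d}$. A \emph{frame} is a subset of $V$ that maps bijectively onto part of a basis of $V/K$. A \emph{chain} is a finite integer combination $z=\sum n_{\sigma}\sigma$ of frames with $d$ elements. It is \emph{balanced} if
\[
\sum_{v}n_{\tau\cup\{v\}}\,v\in K+\langle\tau\rangle
\]
for every frame $\tau$ with $d-1$ elements, where $\langle\tau\rangle$ denotes the lattice spanned by $\tau$. The group of balanced chains is denoted $\ZZ(V,K)$. If $d=0$, it is the copy of $\Z$ generated by the empty frame.
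\end{defn}

Orient each basis of $\Z^{n}$ by the standard orientation of $\mathbb{R}^{n}$. The balancing condition then says that the simplicial boundary vanishes, so
\begin{equation}\label{eq:cycles}
\ZZ(\Z^{n},0)=\widetilde{H}_{n-1}(\mathcal{B}_{n};\Z)\otimes\det.
\end{equation}
These cycles are essentially the complete regular multi-fans of \cite{HM}.

Suppose $(V,K')$ and $(K',K)$ are pairs. The \emph{join} $z*w$ of a chain $z$ of $(V,K')$ and a chain $w$ of $(K',K)$ is the chain of $(V,K)$ obtained by extending the union of frames bilinearly. Joins are associative. The \emph{link} of a frame $\rho$ in a chain $z$ of $(V,K)$ is the chain
\[
\lk_{\rho}z=\sum_{\sigma\supset\rho}n_{\sigma}(\sigma\setminus\rho)
\]
of $(V,K+\langle\rho\rangle)$. It is immediate from the definition that joins and links of balanced chains are balanced.

A \emph{fan over $K$} is a fan in $V/K$ together with a lift to $V$ of each primitive ray generator. We identify it with the sum of its lifted maximal cones, which is balanced. The join of a fan over $K'$ in $V$ and a fan over $K$ in $K'$ is a fan over $K$. It describes a toric fiber bundle, which is projective because its base and fiber are.

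Two operations on chains will be used throughout. The \emph{twist} of $z$ at a vector $v$ by $\varepsilon\in K$ replaces $v$ with $v+\varepsilon$ wherever it occurs. The result is
\begin{equation}\label{eq:twist}
z+\lk_{v}z*\bigl(\{v+\varepsilon\}-\{v\}\bigr).
\end{equation}
Given a complement $V_{0}$ of $K$ and a basis $\varepsilon_{1},\ldots,\varepsilon_{q}$ of $K$, repeated twists by the $\pm\varepsilon_{k}$ carry any balanced chain into $\ZZ(V_{0},0)$.

For the second operation, let $\rho$ be a frame with at least two elements, and let $v_{\rho}$ be their sum. The \emph{star subdivision} of $z$ at $\rho$ is
\begin{equation}\label{eq:star}
\Bl_{\rho}z=z+\lk_{\rho}z*\beta_{\rho},\qquad\text{where }\ \beta_{\rho}=\sum_{v\in\rho}\bigl((\rho\setminus\{v\})\cup\{v_{\rho}\}\bigr)-\rho.
\end{equation}
If $P_{\rho}$ is the fan of projective space with ray generators $\rho\cup\{-v_{\rho}\}$, then $\beta_{\rho}=\Bl_{\rho}P_{\rho}-P_{\rho}$. In particular, $\beta_{\rho}$ is balanced.

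The next lemma applies weak factorization to many chains at once.

\begin{lem}\label{simul}
Let $S$ be a nonempty finite set of bases of a lattice $V$ of rank $d\ge1$. There are a fan $\Sigma_{0}$ and frames $\rho_{1},\ldots,\rho_{m}$, each with at least two elements, with the following property. To each chain $z$ supported on $S$ one can assign, linearly in $z$, chains $z=s_{0}(z),\ldots,s_{m}(z)$ of $(V,0)$ and chains $\lambda_{j}(z)$ of $(V,\langle\rho_{j}\rangle)$ so that:
\begin{enumerate}
\item $s_{j}(z)-s_{j-1}(z)=\pm\lambda_{j}(z)*\beta_{\rho_{j}}$, with a sign that depends only on $j$.
\item If $z$ is balanced, then so is each $\lambda_{j}(z)$, and $s_{m}(z)$ is a multiple of $\Sigma_{0}$.
\item If $z$ is a fan, then so is each $s_{j}(z)$, and $s_{m}(z)=\Sigma_{0}$. Each step with $\lambda_{j}(z)\ne0$ is a star subdivision at a cone $\rho_{j}$ with link $\lambda_{j}(z)$, or the inverse of one.
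\end{enumerate}
\end{lem}

\begin{proof}
Choose a fan $\Sigma_{0}$ such that the cone on each $\sigma\in S$ is a union of cones of $\Sigma_{0}$. Let $U$ be the set of vectors that occur in $S$, and let $\pi:\Z^{U}\to V$ send $e_{v}$ to $v$. Let $\Theta$ be the fan of $(\CP^{1})^{U}$. Let $\Delta$ be its subcomplex formed by the cones $\widetilde{\sigma}=\{e_{v}:v\in\sigma\}$ with $\sigma\in S$, together with their faces. The map $\pi$ identifies $\widetilde{\sigma}$ and its lattice with $\sigma$ and $V$.

The common refinement of $\Theta$ and $\pi^{-1}(\Sigma_{0})$ is normal to a polytope, and its cones inside $\Delta$ are regular. Resolve its singularities projectively without changing any regular cone \cite[Theorem 11.1.9]{CLS}, and join $\Theta$ to the resulting fan by Theorem \ref{wf}. Every fan in this sequence refines $\Theta$, so it induces a regular subdivision of $\Delta$. After discarding repetitions, we obtain subdivisions $\Delta=\Delta_{0},\ldots,\Delta_{m}$. Consecutive ones differ by a star subdivision at some cone $\widetilde{\rho}_{j}$, and $\Delta_{m}$ is pulled back from $\Sigma_{0}$.

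Given $z=\sum n_{\sigma}\sigma$, assign the weight $n_{\sigma}$ to each $d$-dimensional cone of $\Delta_{j}$ that lies in $\widetilde{\sigma}$. Let $s_{j}(z)$ be the image of this weighted complex under $\pi$, and set $\rho_{j}=\pi(\widetilde{\rho}_{j})$. Let $\lambda_{j}(z)$ be the image of the weighted link of $\widetilde{\rho}_{j}$ in the coarser of $\Delta_{j-1}$ and $\Delta_{j}$. Then (1) holds.

Suppose $z$ is balanced, and consider a $(d-1)$-dimensional cone of $\Delta_{j}$. If it meets the interior of some $\widetilde{\sigma}$, then it has two neighbors, which have equal weights and lie on opposite sides. Otherwise it lies in a facet $\widetilde{\tau}$ of $\Delta$. Its neighbors then correspond to the $\widetilde{\sigma}$ containing $\widetilde{\tau}$, with the same weights and sides. In both cases the images of its neighbors satisfy the balancing condition. Hence $\lambda_{j}(z)$ and $s_{j}(z)$ are balanced. A balanced chain supported on $\Sigma_{0}$ has equal coefficients on adjacent cones, and (2) follows.

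If $z$ is a fan, then $\pi$ maps the union of the corresponding $\widetilde{\sigma}$ homeomorphically onto $V\otimes\mathbb{R}$. Thus $s_{j}(z)$ is a regular subdivision of $z$. It is projective because it is the restriction of a projective subdivision of $\Theta$. This gives (3).
\end{proof}

\begin{prop}\label{span}
The group $\ZZ(V,K)$ is generated by fans over $K$.
\end{prop}

\begin{proof}
Use induction on the dimension, the case $d=0$ being trivial. By twists and Lemma \ref{simul}, any balanced chain differs from a multiple of a fan by a sum of joins of the forms
\[
\lambda*\bigl(\{v+\varepsilon\}-\{v\}\bigr)\qquad\text{and}\qquad\lambda*\beta_{\rho}.
\]
Here $\lambda$ is balanced and of smaller dimension, so it is a combination of fans. The second factors are also differences of fans, namely $(\{v+\varepsilon\}+\{-v\})-(\{v\}+\{-v\})$ and $\Bl_{\rho}P_{\rho}-P_{\rho}$. Since joins of fans are fans, the result follows.
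\end{proof}

Characteristic numbers of chains are computed by localization. Write $\mathcal{P}(V)$ for the ring of integer polynomials on $V$. A frame $\sigma$ with $d$ elements decomposes each $\xi\in V$ as
\[
\xi=\sum_{v\in\sigma}x_{v}^{\sigma}\,v+\pr_{\sigma}\xi,\qquad\pr_{\sigma}\xi\in K.
\]
For $z\in\ZZ(V,K)$ and $f\in\mathcal{P}(K)$, set
\begin{equation}\label{eq:I}
(I_{z}f)(\xi)=\sum_{\sigma}n_{\sigma}\,\frac{f(\pr_{\sigma}\xi)}{\prod_{v\in\sigma}x_{v}^{\sigma}}.
\end{equation}

\begin{lem}\label{integral}
The operator $I_{z}$ maps $\mathcal{P}(K)$ to $\mathcal{P}(V)$ and lowers degrees by $d$. Moreover, $I_{z*w}=I_{z}\circ I_{w}$.
\end{lem}

\begin{proof}
The sum \eqref{eq:I} has at most simple poles, and they lie along the zeros of primitive linear forms $x$. The frames that contribute to a pole along $x=0$ are those of the form $\tau\cup\{v\}$ with $\ker x=K+\langle\tau\rangle$. For these, $1/x_{v}^{\sigma}=x(v)/x$, and the rest of the summand restricts to a function on $\ker x$ that depends only on $\tau$. The residue therefore vanishes by the balancing condition. By Gauss's lemma, $I_{z}f$ is an integer polynomial. The formula for joins follows by decomposing $\xi$ first with respect to a frame of $z$ and then with respect to a frame of $w$.
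\end{proof}

For an abelian group $A$, extend $I_{z}$ to $\mathcal{P}(K)\otimes A$. Primitive linear forms are not zero divisors on $\mathcal{P}(V)\otimes A$. Thus \eqref{eq:I} remains valid, and such forms may be cleared from denominators or canceled, even when $A$ has torsion.

\begin{defn}
For a pair $(V,K)$ of dimension $d$, let $R_{d}(K)$ be the group of coinvariants of $\ZZ(V,K)$ under the automorphisms of $V$ that fix $K$ pointwise. It depends only on $d$ and $K$. Write $R(K)=\bigoplus_{d}R_{d}(K)$ and $R=R(0)$, and let $R_{+}$ be the part of $R$ of positive degree.
\end{defn}

Direct sums of lattices and unions of frames give products $R(K_{1})\times R(K_{2})\to R(K_{1}\oplus K_{2})$. These make $R$ a commutative graded ring and $R(K)$ a graded $R$-module.

Let $l_{1},\ldots,l_{q}$ be coordinates on $K$, extended linearly to $V$. A fan over $K$ determines a toric variety $X$ with line bundles
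\[
L_{k}=\OO\Bigl(-\sum_{v}l_{k}(v)D_{v}\Bigr),\qquad k=1,\ldots,q,
\]
where the $D_{v}$ are the invariant prime divisors. A different extension of $l_{k}$ changes this divisor by a principal one. We thus obtain a class in $\Omega_{2d}^{U}(BT^{q})$, where $BT^{q}=(\CP^{\infty})^{q}$.

Recall that $\Omega_{*}^{U}(BT^{q})$ is a free $\Omega_{*}^{U}$-module, with a basis given by the products $\CP^{I}=\CP^{i_{1}}\times\cdots\times\CP^{i_{q}}$ and their $q$ hyperplane bundles. Its elements are determined by their Chern numbers. Its quotient by the positive-degree part of $\Omega_{*}^{U}$ is $H_{*}(BT^{q};\Z)$, which is dual to $\mathcal{P}(K)$.

\begin{prop}\label{kappa}
Taking cobordism classes of fans over $K$ induces surjective homomorphisms
\[
\kappa:R_{d}(K)\longrightarrow\Omega_{2d}^{U}(BT^{q})
\]
that are compatible with products. If $f\in\mathcal{P}(K)$ has degree $d$, then $I_{z}f$ is the value of $f$ on the homology class of $\kappa(z)$.
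\end{prop}

\begin{proof}
At the fixed point of $X$ corresponding to $\sigma$, the tangent weights are the $x_{v}^{\sigma}$. The weights of the $L_{k}$ are the coordinates of $\pr_{\sigma}\xi$. By the localization formula, every Chern number of $(X;L_{1},\ldots,L_{q})$ is a sum over $\sigma$ of a term that depends only on $\sigma$. For the numbers that involve only the $L_{k}$, this sum is \eqref{eq:I}. Hence every linear relation among fans over $K$ also holds among their cobordism classes.

By Proposition \ref{span}, $\kappa$ is defined on all of $\ZZ(V,K)$. It descends to $R_{d}(K)$ because an automorphism fixing $K$ does not change the isomorphism class of $(X;L_{1},\ldots,L_{q})$. It is surjective because the $\CP^{I}$ are toric and smooth projective toric varieties generate $\Omega_{*}^{U}$ \cite{BR}.
\end{proof}

By \eqref{eq:cycles}, Theorem \ref{coinv} is the case $K=0$ of the following.

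\begin{thm}\label{main}
For every $n\ge0$ and every lattice $K$ of rank $q\ge0$, the map $\kappa:R_{n}(K)\to\Omega_{2n}^{U}(BT^{q})$ is an isomorphism.
\end{thm}

The case $n=0$ is clear. In the next two sections, fix $n\ge1$ and assume that Theorem \ref{main} holds in all dimensions less than $n$, for all $K$. Since $\kappa$ is surjective, it will be enough to bound the number of generators of $R_{n}(K)$.

\section{Toric Relations for Line Bundles}

The inductive hypothesis implies that the fiber bundles with a given fiber are all governed by one polynomial.

\begin{lem}\label{Phi}
Let $\varphi:R_{n}(K)\to A$ be a homomorphism that vanishes on $R_{i}\cdot R_{n-i}(K)$ for $0<i<n$. Let $w\in\ZZ(K',K)$, where $(K',K)$ has dimension $r$ and $1\le r\le n$. There is a unique homogeneous polynomial $\Phi_{w}\in\mathcal{P}(K')\otimes A$ of degree $n-r$ such that
\[
\varphi(z*w)=I_{z}\Phi_{w}
\]
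for every balanced chain $z$ of every $(n-r)$-dimensional pair $(V,K')$.

Set $\Phi_{w}=0$ if $r>n$. Then $\Phi_{w}$ is linear in $w$ and natural under isomorphisms that fix $K$ pointwise. For any balanced chain $w'$ of a pair $(K'',K')$,
\begin{equation}\label{eq:trans}
\Phi_{w'*w}=I_{w'}\Phi_{w}.
\end{equation}
\end{lem}

\begin{proof}
An automorphism of $V$ that fixes $K'$ also fixes $w$ and $K$. Thus $z\mapsto\varphi(z*w)$ is a homomorphism on $R_{n-r}(K')$. It vanishes on $R_{+}\cdot R(K')$, because $(y\times z)*w=y\times(z*w)$ for $y\in R$ and because $r\ge1$. Since $n-r<n$, the inductive hypothesis shows that it factors through $H_{2(n-r)}(BT^{q+r};\Z)$. It is therefore given by a unique polynomial with coefficients in $A$, and Proposition \ref{kappa} gives the stated formula.

Linearity and naturality follow from uniqueness. So does \eqref{eq:trans}, since
\[
\varphi(z*w'*w)=I_{z*w'}\Phi_{w}=I_{z}I_{w'}\Phi_{w}.
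\]
If $(K'',K)$ has dimension greater than $n$, both sides of \eqref{eq:trans} vanish for degree reasons.
\end{proof}

\begin{prop}\label{bundles}
The degree $n$ part of $R(K)/(R_{+}\cdot R(K))$ can be generated by as many elements as there are monomials of degree $n$ in $q$ variables.
\end{prop}

\begin{proof}
Call this group $A$, and apply Lemma \ref{Phi} to the quotient map $\varphi:R_{n}(K)\to A$. Let $\varepsilon_{1},\ldots,\varepsilon_{q}$ be a basis of $K$, and let $l=\sum l_{k}\varepsilon_{k}$ denote a variable point of $K$. For a one-element frame $\{v\}$, set $w_{k}(v)=\{v-\varepsilon_{k}\}-\{v\}$ and
\[
E_{k}(l;x)=x\,\Phi_{w_{k}(v)}(xv+l).
\]
By naturality, this homogeneous polynomial of degree $n$ does not depend on $v$. Twists by the $\pm\varepsilon_{k}$ carry any balanced chain into a complement of $K$, where it represents an element of $R_{n}\cdot R_{0}(K)$. By \eqref{eq:twist}, the coefficients of the $E_{k}$ therefore generate $A$.

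We derive two identities in the lattice $K\oplus\Z v\oplus\Z v'$, evaluating at $\xi=xv+yv'+l$. The chain $w_{k}(v)*w_{j}(v')$ is a join in either order. Applying \eqref{eq:trans} in both ways and multiplying by $xy$ gives
\begin{equation}\label{eq:commute}
E_{j}(l+x\varepsilon_{k};y)-E_{j}(l;y)=E_{k}(l+y\varepsilon_{j};x)-E_{k}(l;x).
\end{equation}

For the second identity, we first check that $\Phi_{\beta}=0$ when $\beta=\beta_{\{v,v'\}}$. We may assume $n\ge2$. Put $V_{0}=\langle v,v'\rangle$. By the inductive hypothesis, $R_{n-2}(V_{0}\oplus K)$ is generated by products $z_{1}\times z_{2}$ with $z_{1}\in R(V_{0})$ and $z_{2}\in R(K)$. For these,
\[
(z_{1}\times z_{2})*\beta=(z_{1}*\beta)\times z_{2}\in R_{+}\cdot R(K),
\]
as required. The same argument applies to $\beta_{\{v-\varepsilon_{k},v'\}}$.

Now set $u=v+v'$. Twisting $\beta$ by $-\varepsilon_{k}$, first at $v$ and then at $u$, shows that
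\[
\beta_{\{v-\varepsilon_{k},v'\}}-\beta_{\{v,v'\}}=\bigl(\{u\}-\{v'\}\bigr)*w_{k}(v)+\bigl(\{v-\varepsilon_{k}\}+\{v'\}\bigr)*w_{k}(u).
\]
By \eqref{eq:trans},
\[
0=\frac{E_{k}(l;x-y)}{(x-y)y}-\frac{E_{k}(l;x)}{xy}+\frac{E_{k}(l+(x-y)\varepsilon_{k};y)}{y(x-y)}+\frac{E_{k}(l;x)}{x(y-x)}.
\]
Multiplying by $y(x-y)$ and replacing $x$ with $x+y$ gives
\begin{equation}\label{eq:add}
E_{k}(l;x+y)=E_{k}(l;x)+E_{k}(l+x\varepsilon_{k};y).
\end{equation}

Write $l^{<k}=\sum_{i<k}l_{i}\varepsilon_{i}$. The polynomial $E_{k}(l^{<k};l_{k})$ involves only monomials whose last variable is $l_{k}$. As $k$ varies, these polynomials therefore have one coefficient for each monomial of degree $n$ in $l_{1},\ldots,l_{q}$. Pass to the quotient of $A$ by these coefficients. It remains to show that every $E_{k}$ vanishes there.

Suppose $E_{j}=0$ for all $j>k$. By \eqref{eq:commute}, $E_{k}$ does not depend on the $l_{j}$ with $j>k$. Then \eqref{eq:add} gives
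\[
E_{k}(l;x)=E_{k}(l^{<k};l_{k}+x)-E_{k}(l^{<k};l_{k})=0.
\]
Descending induction on $k$ completes the proof.
\end{proof}

\section{Toric Relations Modulo Decomposables}

Now take $K=0$, and let $Q_{n}=R_{n}/\sum_{0<i<n}R_{i}R_{n-i}$. We will show that $Q_{n}$ is cyclic. The first step is to reduce all blow-ups to those of codimension two.

\begin{lem}\label{codim2}
Let $\rho$ be a frame that is the disjoint union of $\{v_{1},v_{2}\}$ and a nonempty set $\rho'$. Put $u=v_{1}+v_{2}$ and
\[
\eta=\sum_{v\in\rho'}\bigl((\rho'\setminus\{v\})\cup\{v_{\rho}\}\bigr)-\rho'.
\]
Then
\begin{equation}\label{eq:codim2}
\beta_{\rho}=\bigl(\{v_{1}\}+\{v_{2}\}\bigr)*\beta_{\rho'\cup\{u\}}-\eta*\beta_{\{v_{1},v_{2}\}},
\end{equation}
and both terms on the right are joins of balanced chains.
\end{lem}

\begin{proof}
The chain $\{v_{1}\}+\{v_{2}\}$ is balanced modulo $\langle\rho',u\rangle$. The chain $\eta$ is balanced modulo $\langle v_{1},v_{2}\rangle$, because $v_{\rho}$ is congruent to the sum of the elements of $\rho'$. The first term on the right of \eqref{eq:codim2} equals
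\[
\bigl(\rho'\cup\{v_{1},v_{\rho}\}\bigr)+\bigl(\rho'\cup\{v_{2},v_{\rho}\}\bigr)+\eta*\bigl(\{v_{1},u\}+\{v_{2},u\}\bigr).
\]
Subtracting $\eta*\beta_{\{v_{1},v_{2}\}}$ replaces the last summand with $\eta*\{v_{1},v_{2}\}$, and the result is $\beta_{\rho}$.
\end{proof}

We also need Lazard's lemma.

\begin{lem}[\cite{Lazard}]\label{lazard}
Let $A$ be an abelian group, and let $\Gamma\in A[a,b]$ be homogeneous of degree $m\ge2$. Suppose that $\Gamma(a,b)=\Gamma(b,a)$ and
\[
\Gamma(a,b)+\Gamma(a+b,c)=\Gamma(a,b+c)+\Gamma(b,c).
\]
Then $\Gamma=\gamma C_{m}$ for some $\gamma\in A$, where $C_{m}$ is $(a+b)^{m}-a^{m}-b^{m}$ divided by the greatest common divisor of its coefficients.
\end{lem}

\begin{prop}\label{cyclic}
The group $Q_{n}$ is cyclic.
\end{prop}

\begin{proof}
Every balanced chain of $(\Z,0)$ is a multiple of the fan of $\CP^{1}$, so assume $n\ge2$. Apply Lemma \ref{Phi} to the quotient map $R_{n}\to Q_{n}$. With $p_{v}=\{v\}+\{-v\}$, define
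\[
\Pi(x)=\Phi_{p_{v}}(xv),\qquad B(x_{1},x_{2})=\Phi_{\beta_{\{v_{1},v_{2}\}}}(x_{1}v_{1}+x_{2}v_{2}).
\]
These polynomials describe $\CP^{1}$-bundles and blow-ups of codimension two. They have degrees $n-1$ and $n-2$. By naturality, they do not depend on the chosen vectors, $\Pi$ is even, and $B$ is symmetric.

Apply Lemma \ref{simul} to a set of bases that supports both a given balanced chain and the fan of $(\CP^{1})^{n}$. This shows that the chain differs from a multiple of that fan by a sum of joins $\lambda*\beta_{\rho}$ with $\lambda$ balanced. The fan of $(\CP^{1})^{n}$ is zero in $Q_{n}$. By repeated use of Lemma \ref{codim2}, each $\rho$ may be assumed to have two elements. Hence the coefficients of $B$ generate $Q_{n}$.

Define a homogeneous polynomial of degree $n+1$ by
\begin{equation}\label{eq:Gamma}
\Gamma(a,b)=ab\bigl((a+b)B(a,a+b)-\Pi(b)\bigr).
\end{equation}
Since $\Pi$ is even and $B$ is symmetric, direct substitution gives
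\begin{equation}\label{eq:inverse}
\Gamma(a,b)+\Gamma(a+b,-b)=b^{2}\Pi(b)=\Gamma(b,-b).
\end{equation}
We claim that $\Gamma$ satisfies the hypotheses of Lemma \ref{lazard}.

For symmetry, let $e_{1},e_{2}$ be a basis and put $u=e_{1}-e_{2}$. Expanding both sides shows that
\[
\beta_{\{u,e_{2}\}}-\beta_{\{-u,e_{1}\}}=\bigl(\{e_{1}\}-\{e_{2}\}\bigr)*p_{u}.
\]
Apply \eqref{eq:trans} at the point
\[
\xi=ae_{1}+be_{2}=au+(a+b)e_{2}=-bu+(a+b)e_{1}.
\]
The result is
\[
B(a,a+b)-B(b,a+b)=\frac{\Pi(b)-\Pi(a)}{a+b},
\]
which says that $\Gamma(a,b)=\Gamma(b,a)$.

For the cocycle equation, take $\rho=\{v_{1},v_{2},v_{3}\}$ and set $\Psi(x_{1},x_{2},x_{3})=\Phi_{\beta_{\rho}}(\sum x_{i}v_{i})$. By \eqref{eq:codim2} and \eqref{eq:trans},
\[
\Psi(x_{1},x_{2},x_{3})=\frac{B(x_{2},x_{3})-B(x_{1},x_{3})}{x_{1}-x_{2}}+\frac{B(x_{1},x_{2})-B(x_{1}-x_{3},x_{2}-x_{3})}{x_{3}}.
\]
On the other hand, $\Psi$ is symmetric by naturality. Substitute $x_{1}=a$, $x_{2}=a+b$, and $x_{3}=a+b+c$ into the equation $\Psi(x_{1},x_{3},x_{2})=\Psi(x_{1},x_{2},x_{3})$, and multiply by $b(b+c)x_{2}x_{3}$. Collecting terms yields
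\begin{multline*}
ab\,x_{2}B(a,x_{2})+c\,x_{2}x_{3}B(x_{2},x_{3})-a(b+c)\,x_{3}B(a,x_{3})\\
=b(b+c)\bigl(x_{3}B(-b,c)-x_{2}B(-b-c,-c)\bigr).
\end{multline*}
The right side has degree at most one in $a$. By \eqref{eq:Gamma}, the left side equals
\[
\Gamma(a,b)+\Gamma(a+b,c)-\Gamma(a,b+c)+ab\Pi(b)+(a+b)c\,\Pi(c)-a(b+c)\Pi(b+c).
\]
Therefore the polynomial
\[
D(a,b,c)=\Gamma(a,b)+\Gamma(a+b,c)-\Gamma(a,b+c)-\Gamma(b,c)
\]
has degree at most one in $a$. It vanishes at $a=0$. Since $\Gamma$ is symmetric, $D(c,b,a)=-D(a,b,c)$, so the same two statements hold for $c$. By homogeneity, $D=\delta\,ab^{n-1}c$ for some $\delta\in Q_{n}$. But $D(a,b,-b)=0$ by \eqref{eq:inverse}, so $\delta=0$. This proves the claim.

By Lemma \ref{lazard}, $\Gamma=\gamma C_{n+1}$ for some $\gamma\in Q_{n}$. In the quotient $Q_{n}/\Z\gamma$ we have $\Gamma=0$. Then $\Pi=0$ by \eqref{eq:inverse}, and so $B=0$ by \eqref{eq:Gamma}. Thus $\gamma$ generates $Q_{n}$.
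\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $p(n)$ be the number of partitions of $n$. For $0<i<n$, choose $\alpha_{i}\in R_{i}$ mapping to a polynomial generator of $\Omega_{*}^{U}$. By the inductive hypothesis, $\sum_{0<i<n}R_{i}R_{n-i}$ is generated by the $p(n)-1$ monomials of degree $n$ in the $\alpha_{i}$. By Proposition \ref{cyclic}, $R_{n}$ is generated by $p(n)$ elements. It maps onto $\Omega_{2n}^{U}\cong\Z^{p(n)}$, so this map is an isomorphism.

For general $K$, the degree $n$ part of $R_{+}\cdot R(K)$ is generated by the products $y\times\CP^{I}$, where $|I|<n$ and $y$ runs through a basis of $R_{n-|I|}$. By Proposition \ref{bundles}, one further generator for each $I$ with $|I|=n$ suffices to generate $R_{n}(K)$. The total number of generators is $\sum_{|I|\le n}p(n-|I|)$, which is the rank of the free abelian group $\Omega_{2n}^{U}(BT^{q})$. Hence the surjection $\kappa$ is an isomorphism.
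\end{proof}

\begin{example}
Take $\varphi$ to be the Milnor number $s_{n}$, with $n\ge2$. The tangent bundle of the base of a fiber bundle does not contribute to $s_{n}$, so
\[
\Phi_{w}=\sum_{\sigma}n_{\sigma}\frac{\sum_{v}(x_{v}^{\sigma})^{n}}{\prod_{v}x_{v}^{\sigma}}.
\]
This gives $\Pi(x)=(1-(-1)^{n})x^{n-1}$ and
\[
\Gamma(a,b)=a^{n+1}+b^{n+1}-(a+b)^{n+1}.
\]
The greatest common divisor of the coefficients of $\Gamma$ is $p$ if $n+1$ is a power of a prime $p$, and it is $1$ otherwise. These are exactly the Milnor numbers of the polynomial generators of $\Omega_{*}^{U}$, up to sign.
\end{example}

\section{Toric Relations from Blow-ups}

To pass from Theorem \ref{coinv} to Theorem \ref{presentation}, we must show that the blow-up relations imply every linear relation among fans. Fix a lattice $V$ of rank $n$. Call a function $\psi$ from fans in $V$ to an abelian group \emph{local} if $\psi(\Bl_{\rho}\Sigma)-\psi(\Sigma)$ depends only on $\rho$ and $\lk_{\rho}\Sigma$.

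\begin{lem}\label{twistlocal}
Let $\psi$ be local. Let $z$ be a fan over $K$ in $V$, and let $F$ be a fan in $K$. Let $z'$ be the twist of $z$ by $\varepsilon\in K$ at one of its vectors $v$, and put $\lambda=\lk_{v}z$. Then
\[
\psi(z'*F)-\psi(z*F)=\psi(\lambda*F^{+})-\psi(\lambda*F^{-}),
\]
where $F^{+}=(\{v+\varepsilon\}+\{-v\})*F$ and $F^{-}=(\{v\}+\{-v\})*F$ are fans in $K+\Z v$.
\end{lem}

\begin{proof}
Join $F^{-}$ to $F^{+}$ by a sequence $F_{0},\ldots,F_{m}$ as in Theorem \ref{wf}. Every $F_{j}$ contains the cones of $\{-v\}*F$. Set
\[
\Sigma_{j}=z*F+\lambda*(F_{j}-F^{-}),
\]
so that $\Sigma_{0}=z*F$ and $\Sigma_{m}=z'*F$.

Each $\Sigma_{j}$ is a fan. Indeed, suppose that $F_{j}$ refines $F^{-}$. Then it subdivides the cones of $\{v\}*F$ without changing $F$, and $\Sigma_{j}$ is the induced regular subdivision of $z*F$. Since $F_{j}$ is projective, it is cut out of $F^{-}$ by a piecewise linear function that is convex on each cone of $F^{-}$. This function may be taken to vanish on the rays of $F^{-}$, and hence on $K$. Extending it by zero on the other rays of $z*F$ shows that $\Sigma_{j}$ is projective. If $F_{j}$ refines $F^{+}$, the same argument applies with $z'$ in place of $z$.

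Consider a star subdivision in the sequence, say of $F_{j}$ at $\rho$. The cone $\rho$ does not belong to $\{-v\}*F$, so it contains a vector on the same side of $K$ as $v$. Therefore $\rho$ has the same link $\lambda*\lk_{\rho}F_{j}$ in $\Sigma_{j}$ as it does in $\lambda*F_{j}$. The corresponding steps in the two sequences $(\Sigma_{j})$ and $(\lambda*F_{j})$ are both star subdivisions at $\rho$, so they change $\psi$ by the same amount. Summing over the steps gives the formula.
\end{proof}

\begin{prop}\label{additive}
Every local function extends to a homomorphism on $\ZZ(V,0)$.
\end{prop}

\begin{proof}
We prove the following statement by induction on $d$.
\begin{quote}
Let $(V,K)$ have dimension $d$, and let $F$ be a fan in $K$. If fans $z_{i}$ over $K$ satisfy $\sum n_{i}z_{i}=0$, then $\sum n_{i}\psi(z_{i}*F)=0$.
\end{quote}
The case $d=n$ proves the proposition, by Proposition \ref{span}. The case $d=0$ is trivial.

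Twist all of the $z_{i}$ at the same vector $v$ by the same $\varepsilon\in K$. This preserves the relation among them. By Lemma \ref{twistlocal}, it changes $\sum n_{i}\psi(z_{i}*F)$ by
\[
\sum n_{i}\bigl(\psi(\lk_{v}z_{i}*F^{+})-\psi(\lk_{v}z_{i}*F^{-})\bigr),
\]
where the sum is over those $z_{i}$ in which $v$ occurs. Since $\sum n_{i}\lk_{v}z_{i}=0$, this change is zero by induction. We may therefore assume that all of the $z_{i}$ are fans in one complement $V_{0}$ of $K$.

Now apply Lemma \ref{simul} in $V_{0}$ to all of their maximal cones. Consider the $j$th step, and write $\rho=\rho_{j}$. If $\lambda_{j}(z_{i})\ne0$, this step subdivides at $\rho$, or undoes such a subdivision, and the link of $\rho$ after joining with $F$ is $\lambda_{j}(z_{i})*F$. The cone $\rho$ has the same link in the fan $\lambda_{j}(z_{i})*P_{\rho}*F$. By locality, the step changes the sum by
\[
\pm\sum n_{i}\bigl(\psi(\lambda_{j}(z_{i})*\Bl_{\rho}P_{\rho}*F)-\psi(\lambda_{j}(z_{i})*P_{\rho}*F)\bigr),
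\]
where the sum is over those $i$ with $\lambda_{j}(z_{i})\ne0$. These $\lambda_{j}(z_{i})$ are fans over $K+\langle\rho\rangle$, and $\sum n_{i}\lambda_{j}(z_{i})=0$ by linearity. So this change is also zero by induction.

After the last step, every $z_{i}$ has become $\Sigma_{0}$. The relation then reads $\sum n_{i}=0$, so the sum vanishes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{presentation}]
Let $G$ be the group with the stated presentation. By \eqref{eq:star}, its relations hold in $R_{n}$, which gives a homomorphism $G\to R_{n}$. Conversely, the function that sends a fan to its class in $G$ is local, so it extends to $\ZZ(\Z^{n},0)$ by Proposition \ref{additive}. The extension is invariant under $\GL_{n}(\Z)$ because it is invariant on fans, and these generate. It therefore defines a homomorphism $R_{n}\to G$. The two maps are inverse to each other on generators, and $R_{n}\cong\Omega_{2n}^{U}$ by Theorem \ref{main}.
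\end{proof}

\begin{proof}[Proof of Theorem \ref{pairing}]
Blow-ups of the same type have the same effect on the cobordism class, so the condition is sufficient.

For the converse, let $T$ be the free abelian group on the set of types. Define the \emph{weight} of a sequence of blow-ups, blow-downs, and isomorphisms to be the sum in $T$ of the types blown up minus the sum of the types blown down. Any two smooth projective toric varieties of dimension $n$ are joined by such a sequence, by Theorem \ref{wf}. The weights of the closed sequences based at a given variety therefore form a subgroup $H\subset T$ that does not depend on the base point.

Fix a variety $X_{0}$, and let $\psi(X)\in T/H$ be the weight of any sequence from $X_{0}$ to $X$. The change in $\psi$ under a blow-up is the type of that blow-up. By Theorem \ref{presentation}, $\psi$ factors through $\Omega_{2n}^{U}$. Thus if $X$ and $Y$ are cobordant, then any sequence from $X$ to $Y$ has its weight $h$ in $H$. Following it with a closed sequence of weight $-h$ gives a sequence of weight zero.
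\end{proof}

\begin{example}
In dimension three, write $\mathrm{pt}$ for the type of a fixed point and $(a,b)$ for the type of an invariant curve with normal bundle $\OO(a)\oplus\OO(b)$. Let $\ell$ be an invariant line in a fiber $\CP^{2}$ of $X=\CP^{1}\times\CP^{2}$ over a fixed point of $\CP^{1}$. Blow up $\ell$, and then contract that fiber to a point. The result is a nontrivial $\CP^{2}$-bundle $Y$ over $\CP^{1}$ that is cobordant to $X$. This sequence has weight $(1,0)-\mathrm{pt}$, so its steps cannot be paired off.

To correct it, blow up a fixed point of $\ell$ and then the strict transform of $\ell$. The same variety is obtained by blowing up $\ell$ and then a fiber of the exceptional divisor. In both cases the second center has type $(0,-1)$. Going out by the first route and back by the second gives a closed sequence at $X$ of weight $\mathrm{pt}-(1,0)$. Together, the six steps join $X$ to $Y$ as in Theorem \ref{pairing}.
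\end{example}

\section{Conclusion}

The relations found here can be used to recognize Chern numbers. For instance, many invariants of toric varieties are computed as sums over the torus-fixed points. Theorem \ref{coinv} immediately gives the following, with no assumption on the form of the summands.

\begin{cor}
Let $f$ be any function from the set of bases of $\Z^{n}$ to an abelian group $A$. Suppose that the sum of $f$ over the maximal cones of a fan depends only on the isomorphism class of the toric variety. Then this sum is given by a homomorphism $\Omega_{2n}^{U}\to A$.
\end{cor}

The results also show that toric degenerations suffice in the theorem of Levine and Pandharipande. If $Z\subset X$ is an invariant subvariety with normal bundle $N$, then the degeneration to the normal cone is toric. Its double point relation is
\begin{equation}\label{eq:dp}
[X]=[\Bl_{Z}X]+[\mathbb{P}(N\oplus\OO)]-[\mathbb{P}_{\mathbb{P}(N)}(\OO(1)\oplus\OO)].
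\end{equation}
This relation holds in $\Omega_{*}^{U}$ \cite{LP}, and its last two terms depend only on the type of the blow-up. It therefore implies the relations of Theorem \ref{presentation}.

\begin{cor}
The group $\Omega_{2n}^{U}$ is generated by the $n$-dimensional smooth projective toric varieties, subject only to the relations \eqref{eq:dp}.
\end{cor}

Two questions are left open. First, the proof of Theorem \ref{pairing} passes through weak factorization, and it gives no useful bound on the number of blow-ups that are needed. It would be interesting to bound this number in terms of the two fans. Second, one can equip each fan with a homomorphism from a fixed compact abelian Lie group to its torus before taking coinvariants. The resulting ring maps to the equivariant complex cobordism ring of that group. The counting argument of Section 4 does not apply to this map, and we do not know whether it is an isomorphism.

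\end{document}
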